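\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fc}{\mathfrak c}
\newcommand{\bp}{\mathbf p}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\tp}{^{\mathsf T}}
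\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\av}[1]{\langle#1\rangle}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Critical edge universality for arbitrary deformations]{Non-Hermitian critical edge universality\\ for arbitrary deformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove universality of the local eigenvalue statistics of $A+X$ at critical edge points for deterministic matrices $A$ that need not be normal. The random matrix $X$ may be real or complex, and its independent entries need only $p>8/3$ bounded moments. This exponent is optimal. The limits are obtained from a quadratic pencil of two Ginibre matrices, and they include a continuum of universality classes that no normal deformation produces. The result extends the theorem of Cipolloni, Erd\H os and Ji, which concerns normal $A$ and complex $X$ with moments of all orders.
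\end{abstract}
\maketitle

\section{Introduction}

For mean-field Hermitian random matrices, the local eigenvalue statistics are decided by the symmetry class and by the local shape of the density: bulk, square-root edge or cusp. A similar picture has emerged for non-Hermitian matrices. For a matrix $X$ with i.i.d.\ entries, universality was proved under four-moment matching in \cite{TV15}, and without it in \cite{CES} at the edge and in \cite{MO} in the complex bulk. Adding a deterministic matrix $A$ creates a further regime. By \cite{EJ}, at a regular boundary point the limiting density of $A+X$ either jumps (a \emph{sharp edge}) or vanishes at least quadratically (a \emph{critical edge}). Sharp edges are universal for general $A$, in both symmetry classes \cite{CCEJ}.

\subsection{Main result}
Less is known about critical edges. Their scaling was first seen in averaged characteristic polynomials \cite{BGN}. Liu and Zhang \cite{LZ} computed the limiting correlation functions for complex Gaussian $X$ and normal $A$ with finitely many distinct eigenvalues. Cipolloni, Erd\H os and Ji \cite[Theorem 2.7]{CEJ} proved that these limits are universal for normal $A$ and complex $X$ with moments of all orders, provided that a shape parameter $\alpha(A)$ converges at a polynomial rate to a point of $(-1/3,1]$. They also showed that $\alpha$ ranges over all of $(-1,1]$ once normality is dropped, and they left the non-normal and the real case open. To our knowledge, even the existence of a limit was unknown for $\alpha<-1/3$ and at real critical points of real matrices.

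Theorem~\ref{thm:main} and Corollary~\ref{cor:crit} settle both cases. They cover every $\alpha\in(-1,1]$, with no condition on the rate of convergence. The error bound is polynomial and uniform through the transition from critical to sharp edges. The moment assumption is lowered to $p>8/3$, and we show that $p=8/3$ does not suffice. This improvement also applies to sharp edges and to $X$ itself, for which \cite{CES,CCEJ} assume all moments. (The exponent $8/3$ also occurs, for a different statistic, in \cite{BLX}.)

Under this weak moment assumption we prove convergence in law of the eigenvalue process. For convergence of the correlation functions we still assume all moments (Corollary~\ref{cor:corr}). We compute the complex one-point function, but we give no closed formulas for the other correlation functions of the new processes.

\subsection{Method and novelties}
The eigenvalues are the zeros of $\det(1+YR(w))$, where $Y=\sqrt NX$ and $R(w)$ is a rescaled resolvent of $A$. We compare such determinants along paths of deformations, an idea due to \cite{LS} in the Hermitian case and to \cite{CCEJ,CEJ} in ours. However, we allow \emph{any} holomorphic family $R(w)$, of any size and rank. Paths can then be written down by direct sums, and normality plays no role. We choose paths along which two traces are stationary. As a result, only the orders of magnitude of the coefficients in the Gaussian expansion matter, and no cancellation has to be computed.

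The second ingredient replaces an exactly solvable reference model. Appending a very large block of very small norm to $R$ changes the effective value of $N$ while almost preserving the law of the zeros. Hence different dimensions can be compared, and the limit exists by a Cauchy argument.

Third, we use neither a regularization nor a local law, except in Corollary~\ref{cor:corr}. The a priori bounds come from one positive and one negative moment of a determinant. A cutoff in the entrywise $\ell^4$ norm of the resolvent then permits a Lindeberg replacement that tolerates very large entries. Smooth cutoffs and the random sampling of Girko's integral are adapted from Tao and Vu (see \cite{TV15}), and the entrywise interpolation from Knowles and Yin \cite{KY}.

\subsection{Notations}
We write $\av{\cdot}$ for the normalized trace, $\norm{\cdot}$ for the operator or Euclidean norm, $\norm{\cdot}_2$ for the Hilbert--Schmidt norm, and $\norm{M}_4^4=\sum_{ab}|M_{ab}|^4$. Also $|M|^2=M^*M$. We fix a smooth $\theta:\R\to[0,1]$ that equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. All assumptions are quantified by one parameter $K\ge2$. The notations $x\lesssim y$ and $x=O(y)$ mean $|x|\le CK^Cy$. The constants $c,C>0$ may change from line to line and may depend on fixed exponents, but not on $K$ or on the dimension.

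\section{Main result}

Let $\F\in\{\R,\C\}$.

\begin{defn}\label{def:X}
A random matrix $X\in\F^{N\times N}$ is an \emph{IID matrix with $p$ moments} if its entries are independent and centered, $\E|X_{ab}|^2=1/N$, $\E|\sqrt NX_{ab}|^p\le K$, and $\E X_{ab}^2=0$ in the case $\F=\C$. The laws of the entries may depend on $a,b,N$. If the entries are Gaussian, $X$ is a \emph{Ginibre matrix}.
\end{defn}

We study the spectrum near the origin, on a scale $\ell$.

\begin{defn}\label{def:A}
Let $A\in\C^{N\times N}$ be invertible, $B=A^{-1}$, and $\ell\in\C\setminus\{0\}$. Set $\eps=N^{-1/2}\av{(BB^*)^2}^{1/2}$ and define the \emph{parameter} $\bp=(\tau,b,\chi,\sigma)\in\R\times\C\times\C\times[0,\infty)$ by
\[
\tau=\frac{\av{BB^*}-1}{\eps},\qquad b=\frac{\ell\av{B^2B^*}}{\eps},\qquad
\chi=\frac{\ell^2\av{B^3B^*}}{\eps},\qquad \sigma^2=\frac{|\ell|^2\av{B^2(B^*)^2}}{\eps}.
\]
We call $(A,\ell)$ an \emph{edge window} if $\norm B\le K$, $|\ell|\le KN^{-1/4}$ and $|\bp|\le K$. We write $\cZ_{A,\ell}=\sum_i\delta_{z_i/\ell}$, where $z_1,\dots,z_N$ are the eigenvalues of $A+X$.
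\end{defn}

To each $\bp$ we associate
\[
q(w)=\frac\tau2+bw+\chi w^2,\qquad h_\bp(w,w')=q(w)+\ol{q(w')}+\sigma^2w\ol{w'}.
\]
For an edge window, $|w|,|w'|<4K$ and $N\ge K^C$, the Neumann series gives
\begin{equation}\label{eq:taylor}
\big\langle(A-\ell w)^{-1}\big((A-\ell w')^{-1}\big)^*\big\rangle=1+\eps h_\bp(w,w')+O(|\ell|^3).
\end{equation}
The origin is a \emph{critical edge} in the sense of \cite{CEJ} if $\tau=b=0$. The shape parameter is the ratio of the smaller to the larger eigenvalue of the Hessian of $h_\bp(w,w)$:
\begin{equation}\label{eq:alpha}
\alpha=\frac{\sigma^2-2|\chi|}{\sigma^2+2|\chi|}.
\end{equation}

\begin{defn}\label{def:pencil}
Let $X_1,X_2\in\F^{n\times n}$ be independent Ginibre matrices, and let $\bp$ be real if $\F=\R$. We denote by $\cZ^{\F,n}_\bp$ the counting measure of the zeros of the polynomial
\[
w\longmapsto\det\big(X_1+n^{-1/4}\sigma wX_2+1-n^{-1/2}q(w)\big).
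\]
\end{defn}

Point processes on $\C$ are compared through
\[
\dd_K(\cZ,\cZ')=\sup_{f,\phi}\big|\E\phi(\cZ(f))-\E\phi(\cZ'(f))\big|,\qquad \cZ(f)=\int f\,\dd\cZ.
\]
The supremum is over real $f$ supported in $\{|w|<K\}$ with $\norm f_{C^2}\le K$, and real $\phi$ with $\norm\phi_{C^8(\R)}\le1$. Convergence in $\dd_K$ for all $K$ implies convergence in law for the vague topology.

\subsection{Main result}
We first construct the limits. Let $\Phi$ be the standard normal distribution function.

\begin{thm}\label{thm:limit}
As $n\to\infty$, $\cZ^{\F,n}_\bp$ converges in law to a point process $\cZ^\F_\bp$, and
$\dd_K(\cZ^{\F,n}_\bp,\cZ^\F_\bp)\lesssim n^{-c}$ for $|\bp|\le K$. All moments of smooth linear statistics converge. The limit law and these moments are continuous in $\bp$. The intensity of $\cZ^\C_\bp$ is
\begin{equation}\label{eq:density}
\frac1\pi\Big(|b+2\chi w+\sigma^2\ol w|^2\,\Phi(h)+\sigma^2\big(h\Phi(h)+\Phi'(h)\big)\Big),\qquad h=h_\bp(w,w).
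\end{equation}
\end{thm}

\begin{thm}[Universality]\label{thm:main}
Fix $p>8/3$ and $\fc>0$. Let $X$ be an IID matrix with $p$ moments and let $(A,\ell)$ be an edge window with parameter $\bp$. Then
\[
\dd_K(\cZ_{A,\ell},\cZ)\le CK^CN^{-c},
\]
with $c,C>0$ depending only on $p$ and $\fc$, in each of the following cases:
\begin{enumerate}
\item[(i)] $X$ is complex, and $\cZ=\cZ^\C_\bp$;
\item[(ii)] $X$, $A$ and $\ell$ are real, and $\cZ=\cZ^\R_\bp$;
\item[(iii)] $X$ is real, $|1-\av{BB\tp}|\ge N^{-1/2+\fc}$, and $\cZ=\cZ^\C_\bp$.
\end{enumerate}
\end{thm}

No bound on $\norm A$ is needed here, and $\norm{A^{-1}}$ may grow like a small power of $N$. In the two corollaries $K$ is fixed and $N\to\infty$.

\begin{cor}[Critical edges]\label{cor:crit}
Let $X\in\F^{N\times N}$ be an IID matrix with $p>8/3$ moments. Let $A=A_0-z_0$, with $A_0\in\F^{N\times N}$ and $z_0\in\C$, satisfy
\[
\norm{A_0}\le K,\qquad\norm B\le K,\qquad \av{BB^*}=1,\qquad\av{B^2B^*}=0.
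\]
Choose $\ell$ such that $\sigma=1$, with $\ell>0$ if $\F=\R$, and suppose that $\chi\to\chi_\infty$. Then $\cZ_{A,\ell}$ converges in law
\begin{enumerate}
\item[(a)] to $\cZ^\C_{(0,0,\chi_\infty,1)}$ if $\F=\C$, or if $\F=\R$ and $N^{1/4}|\im z_0|\to\infty$;
\item[(b)] to $\cZ^\R_{(0,0,\chi_\infty,1)}$ if $\F=\R$ and $z_0\in\R$.
\end{enumerate}
\end{cor}

For $\F=\C$ the phase of $\ell$ can be chosen so that $\chi\ge0$. By \eqref{eq:alpha}, the hypothesis on $\chi$ then says only that $\alpha(A)$ converges in $(-1,1]$. The remaining real regime, where $N^{1/4}|\im z_0|$ is bounded, is covered by Theorem~\ref{thm:main}(ii) for $A_0-\re z_0$.

\begin{cor}[Correlation functions]\label{cor:corr}
In any of the cases of Theorem~\ref{thm:main}, suppose that $\bp\to\bp_\infty$ and that one of the following holds:
\begin{enumerate}
\item[(a)] $X$ is a Ginibre matrix;
\item[(b)] the entries of $\sqrt NX$ are copies of a fixed variable with all moments finite, $\tau=0$, and $A=A_0-z_0$ with $A_0\in\F^{N\times N}$, $\norm{A_0}\le K$.
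\end{enumerate}
Then for every $k$ the $k$-point correlation measure of $\cZ_{A,\ell}$ converges vaguely to that of the corresponding limit process with parameter $\bp_\infty$.
\end{cor}

\begin{rem}
For complex entries that have all moments but are not identically distributed, the proof of \cite[Theorem 3.2]{CEJ} reduces the correlation functions at a critical edge to the Ginibre case without using normality. So (a) yields their convergence in that setting too. By (a) and \cite{LZ}, the correlation functions of $\cZ^\C_{(0,0,\chi,1)}$ with $0\le\chi\le1$ are those of Liu and Zhang, which are the $p_{k,\alpha}$ of \cite{CEJ} up to the choice of unit length.
\end{rem}

\subsection{Examples and extensions}

\subsubsection{New universality classes}
For normal $A$ one has $|\chi|\le\sigma^2$. The example of \cite[Section 2.2]{CEJ},
\[
A=(1+s^2/2)^{1/2}\begin{pmatrix}-1&s\\0&1\end{pmatrix}^{\oplus N/2},\qquad s\ge0,
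\]
has a critical edge with $\chi/\sigma^2=1+s^2/2$. Suppose that $\sigma=1$ and $\chi>1/2$. The intensity \eqref{eq:density} grows quadratically along the rays inside a double cone of opening $\arccos(-1/(2\chi))$, and it tends to zero along the rays outside. This angle is invariant under similarities of the plane, and it is below $2\pi/3$ exactly when $\chi>1$. Thus the complex processes with $\alpha<-1/3$ are pairwise different, and none of them arises from normal deformations.

\subsubsection{From critical to sharp edges}
Let $\norm B$ and $\tau$ be bounded. If $N^{1/4}|\av{B^2B^*}|$ is bounded, then $\ell=N^{-1/4}$ gives an edge window. This includes the almost critical regime of \cite[Section 2.2]{CEJ}, whose parameter $\beta$ equals $-\tau\av{(BB^*)^2}^{1/2}$. If $N^{1/4}|\av{B^2B^*}|\to\infty$, then $\ell=\eps/\av{B^2B^*}$ gives $\bp=(\tau,1,0,0)+o(1)$. In this case the pencil is a shifted Ginibre matrix, and the limit is the Ginibre edge process. The choice $A=-1$ gives edge universality for $X$ itself under $p>8/3$ moments.

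\subsubsection{The exponent $8/3$ is optimal}
Let $A=\operatorname{diag}(1,-1)^{\oplus N/2}$ and $\ell=N^{-1/4}$, so that $\bp=(0,0,1,1)$. By \eqref{eq:density}, $\cZ^\C_\bp$ has a point in the unit disc with some probability $3a>0$. Let each entry of $\sqrt NX$ be a standard complex Gaussian times an independent factor. The factor equals $sN^{3/4}$ with probability $aN^{-2}$, and $v$ otherwise, where $v^2=1-as^2N^{-1/2}+O(N^{-2})$ makes the variance one. For fixed $s$, the moments of order $8/3$ are bounded.

With probability at least $1-a$ all factors equal $v$. On this event the matrix is $v(A/v+X^{\rm Gin})$, and its eigenvalue process converges to $\cZ^\C_{(-as^2,0,1,1)}$. For large $s$, \eqref{eq:density} shows that this process has a point in the closed unit disc with probability less than $a$. The total probability is then asymptotically at most $2a$, so Theorem~\ref{thm:main} fails for $p=8/3$.

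\section{Universality along deformation paths}

In this section we state the comparison results behind Theorem~\ref{thm:main} and reduce them to estimates on one smooth observable. Our final bounds have the form $\lesssim\eps^c$ and concern bounded quantities, so they are trivial if $K>\eps^{-\xi}$ for a fixed $\xi>0$. We therefore assume $K\le\eps^{-\xi}$, where $\xi$ is as small as needed in terms of all other exponents. In particular $\eps$ is small.

A \emph{noise} is a $d\times d$ matrix $Y$ with independent centered entries and $\E|Y_{ab}|^2=1$. A \emph{Gaussian noise} has Gaussian entries with $\E Y_{ab}^2=\vartheta\in[0,1]$. It is \emph{complex} if $\vartheta=0$ and \emph{real} if $\vartheta=1$. For $R\in\C^{d\times d}$ put
\[
F=\det(1+YR),\qquad T=R(1+YR)^{-1}.
\]

\begin{defn}\label{def:adm}
A holomorphic family $R:\{|w|<4K\}\to\C^{d\times d}$ is \emph{admissible}, with scale $\eps$ and parameter $\bp$, if $|\bp|\lesssim1$, $\log d\lesssim\log(1/\eps)$, and
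\[
\norm{R(w)}\lesssim\eps,\qquad \Tr R(w)R(w')^*=1+\eps h_\bp(w,w')+O(\eps^{3/2}),\qquad \Tr|R(0)|^4=\eps^2+O(\eps^{5/2}).
\]
It is \emph{real} if $R(\ol w)=\ol{R(w)}$. We write $\cZ_R$ for the counting measure of the zeros of $F(w)=\det(1+YR(w))$, with $\cZ_R=0$ if $F\equiv0$.
\end{defn}

An admissible family decomposes orthogonally as
\begin{equation}\label{eq:decomp}
R(w)=u(w)U+V(w),\qquad U=R(0),\qquad \Tr V(w)U^*=0.
\end{equation}
The definition gives $u=1+O(\eps)$, $\norm V\lesssim\eps$ and $\norm V_2\lesssim\eps^{1/2}$. Hence each matrix $R=R(w)$ satisfies
\begin{equation}\label{eq:crit}
\log d\lesssim\log(1/\eps),\qquad\norm R\lesssim\eps,\qquad\norm R_2^2=1+O(\eps),\qquad\eps^2\lesssim\Tr|R|^4 .
\end{equation}

\begin{prop}[Change of family]\label{prop:family}
Let $R,R'$ be admissible, with the same parameter and with scales $\eps/2\le\eps'\le2\eps$. Their dimensions may differ. Suppose that the noise is complex Gaussian, or that it is real Gaussian and both families are real. Then $\dd_K(\cZ_R,\cZ_{R'})\lesssim\eps^c$.
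\end{prop}

\begin{prop}[Change of symmetry class]\label{prop:sym}
Let $R$ be admissible with $|1-\Tr R(0)R(0)\tp|\ge\eps^{1-\fc}$. Then the laws of $\cZ_R$ for real and for complex Gaussian noise are at $\dd_K$-distance $O(\eps^c)$.
\end{prop}

\begin{prop}[Change of entries]\label{prop:iid}
Let $R$ be admissible with $d=N$ and $N^{-1/2}\lesssim\eps\lesssim N^{-1/2}$. Let $X\in\F^{N\times N}$ be an IID matrix with $p>8/3$ moments. Then the laws of $\cZ_R$ for $Y=\sqrt NX$ and for Gaussian noise over $\F$ are at $\dd_K$-distance $O(N^{-c})$.
\end{prop}

The next lemma contains the a priori bounds. Its proof is in Appendix~\ref{app}.

\begin{lem}\label{lem:apriori}
There is $t_0$ with $4\log(1/\eps)\le t_0\lesssim\log(1/\eps)$ such that every $R$ satisfying \eqref{eq:crit} has the following properties.
\begin{enumerate}
\item[(i)] For every noise, $\E|F|^2\le e^{t_0/2}$.
\item[(ii)] For Gaussian noise and $t\ge t_0$, $\P(\log|F|<-t)\le e^{-t/4}$.
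\item[(iii)] For Gaussian noise and fixed $\delta\in(0,1)$, $\P(\norm T_2>\eps^{-1/2-\delta})\lesssim\eps^{\delta/6}$.
\end{enumerate}
\end{lem}

\subsection{Reduction to finitely many points}
Let $R$ be admissible. By (i) and the sub-mean-value inequality, $\sup_{|w|\le3K}\log|F(w)|\le t$ with probability at least $1-e^{-t}$, for $t\ge t_0$. If in addition $\log|F(0)|\ge-t$, the Poisson--Jensen formula gives
\begin{equation}\label{eq:jensen}
\cZ_R(\{|w|\le K\})\le Ct,\qquad \int_{|w|<K}\big(\log|F(w)|\big)^2\,\dd^2w\lesssim t^2 .
\end{equation}
Let $w_0=0$, and let $w_1,\dots,w_m$ be uniform in $\{|w|<K\}$, independent of each other and of $Y$. Put
\begin{equation}\label{eq:L}
L=\sum_{j=0}^ms_j\log|F(w_j)|,\qquad s_j=\frac{K^2}{2m}\Delta f(w_j)\quad(j\ge1),\qquad s_0=-\sum_{j=1}^ms_j .
\end{equation}
Given $Y$, the mean of $L$ is $\frac1{2\pi}\int\Delta f\log|F|=\cZ_R(f)$. Its conditional variance is $O(t_0^2/m)$ when \eqref{eq:jensen} holds with $t=t_0$. Therefore, for every noise,
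\begin{equation}\label{eq:sample}
|\E\phi(\cZ_R(f))-\E\phi(L)|\lesssim t_0m^{-1/2}+\eps+\P(\log|F(0)|<-t_0).
\end{equation}
From now on we condition on the points. We use only that $\sum s_j=0$ and $\sum|s_j|\lesssim1$, and we abbreviate $R_j=R(w_j)$, $T_j=T(w_j)$.

For Gaussian noise, fix a small $\delta>0$ and set
\begin{equation}\label{eq:Psi}
m=\lceil\eps^{-\delta/12}\rceil,\qquad\Lambda=\eps^{-1/2-2\delta},\qquad\Xi=2\Lambda^{-2}\sum_j\norm{T_j}_2^2,\qquad\Psi=\phi(L)\theta(\Xi).
\end{equation}
Since $(1+YR)^{-1}=1-YT$, the function $\Psi$ vanishes near every point where some $F(w_j)$ does. We extend it by zero there. By Lemma~\ref{lem:apriori} and \eqref{eq:sample}, after averaging over the points,
\begin{equation}\label{eq:reduce}
|\E\phi(\cZ_R(f))-\E\Psi|\lesssim\eps^{\delta/25}.
\end{equation}
We write $x\lessapprox y$, or $x=\wt O(y)$, if $|x|\le C_\delta\eps^{-C\delta}y$ with $C$ independent of $\delta$. This notation absorbs powers of $K$ and of $m$.

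\begin{thm}[Stationary paths]\label{thm:path}
Let $R_t(w)$ be smooth in $t$. Let the noise be complex Gaussian, or let it be real Gaussian and every $R_t$ real. Suppose that $\norm{R_t(w)}\lesssim\eps$ and $\norm{\dot R_t(w)}_2\lesssim1$, and that for all points $v_1,\dots,v_4$ of the disc
\begin{equation}\label{eq:stat}
|\Tr\dot R_t(v_1)R_t(v_2)^*|\lesssim\eps^{3/2},\qquad
|\Tr\dot R_t(v_1)R_t(v_2)^*R_t(v_3)R_t(v_4)^*|\lesssim\eps^{5/2}.
\end{equation}
Then $|\frac{\dd}{\dd t}\E\Psi|\lessapprox\eps^{1/2}$.
\end{thm}

\section{Evolution of the log-determinant}

We now prove Theorem~\ref{thm:path} and Propositions~\ref{prop:sym} and~\ref{prop:iid}. All three use the same expansion.

\subsection{The Gaussian expansion}\label{sec:exp}
Let $Y$ be a Gaussian noise and set
\[
W=\begin{pmatrix}0&Y\\Y^*&0\end{pmatrix},\qquad
\cR_j=\begin{pmatrix}0&R_j^*\\R_j&0\end{pmatrix},\qquad
G_j=\cR_j(1+W\cR_j)^{-1}=\begin{pmatrix}0&T_j^*\\T_j&0\end{pmatrix}.
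\]
Then $L=\frac12\sum s_j\log\det(1+W\cR_j)$ and $\Xi=\Lambda^{-2}\sum\Tr G_j^2$. A \emph{label} $\gamma$ is either an index $j$ or a barred index $\bar j$, and these are the two \emph{types} of labels. We put $W_j=W$, $W_{\bar j}=W\tp$, $\cR_{\bar j}=\cR_j\tp$ and $G_{\bar j}=G_j\tp$. For every label,
\begin{equation}\label{eq:res}
G_\gamma=\cR_\gamma-\cR_\gamma W_\gamma G_\gamma .
\end{equation}
The letter $E$ denotes one of the two projections onto the diagonal blocks, and $E^\perp=1-E$. A block off-diagonal matrix $M$ satisfies $EM=ME^\perp$. So projections can be moved to the left in all products below, and products of an odd number of off-diagonal matrices have trace zero.

Let $\wt W$ be an independent copy of $W$, and let $\partial$ be the derivative in the direction $\wt W$. Then
\begin{equation}\label{eq:der}
\partial G_\gamma=-G_\gamma\wt W_\gamma G_\gamma,\qquad
\partial L=\frac12\sum_js_j\Tr\wt WG_j,\qquad
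\partial\Xi=-2\Lambda^{-2}\sum_j\Tr\wt WG_j^3 .
\end{equation}
For any matrix $M$ independent of $\wt W$,
\begin{equation}\label{eq:wick}
\begin{aligned}
\wt\E\big[\wt W_\gamma M\wt W_{\gamma'}\big]&=\sum_E\big(\vartheta_1\Tr(E^\perp M)E+\vartheta_2EM\tp E^\perp\big),\\
\wt\E\big[\wt W_\gamma\Tr(\wt W_{\gamma'}M)\big]&=\sum_EE(\vartheta_1M+\vartheta_2M\tp)E^\perp .
\end{aligned}
\end{equation}
Here $(\vartheta_1,\vartheta_2)=(1,\vartheta)$ if $\gamma,\gamma'$ have the same type, and $(\vartheta_1,\vartheta_2)=(\vartheta,1)$ otherwise.

A \emph{chain} of length $k\ge0$ is a product $EG_{\gamma_1}\cdots G_{\gamma_k}$. A \emph{weight} is a scalar
\[
\fs=\Lambda^{-2l}\theta^{(l)}(\Xi)\,\phi^{(i)}(L)\prod_\nu\Tr H_\nu,
\]
where the $H_\nu$ are chains of positive length. We also allow $\theta(\cdot/2)$ in place of $\theta$, and $1$ in place of $\phi$. The \emph{degree} of $\fs$ is the total number of factors $G$, minus $2l$. A \emph{monomial} is a product $\fm=\fs H$ of a weight and a chain, and its degree is that of $\fs$ plus the length of $H$. On the support of a weight $\norm{G_\gamma}_2\le2\Lambda$, and traces of chains of length one vanish. Consequently
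\begin{equation}\label{eq:size}
|\fs|\lessapprox\eps^{-\deg\fs/2},\qquad\norm\fm_2\lessapprox\eps^{-\deg\fm/2}\quad\text{if $H$ has positive length}.
\end{equation}

Let $H=EG_{\gamma_1}\cdots G_{\gamma_k}$ with $k\ge1$. We apply \eqref{eq:res} to the first factor and integrate by parts, using $\E[W_\gamma\fm]=\E\wt\E[\wt W_\gamma\partial\fm]$. This writes $\E[\fs H]$ as $E\cR_{\gamma_1}$ times a linear combination of $\wt O(1)$ expected monomials, with coefficients $\wt O(1)$. One of them is $\fs G_{\gamma_2}\cdots G_{\gamma_k}$. We call this a \emph{down step}, and it lowers the degree by one. By \eqref{eq:der} and \eqref{eq:wick}, the others are of three kinds, where $1\le i\le k$:
\begin{enumerate}
\item[(a)] $\fs'H'G_{\gamma_1}\cdots G_{\gamma_k}$ with $H'$ of positive length, when $\partial$ acts on $\fs$;
\item[(b)] $\vartheta_1\fs\Tr(E_*^\perp G_{\gamma_1}\cdots G_{\gamma_i})\,E_*G_{\gamma_i}\cdots G_{\gamma_k}$;
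\item[(c)] $\vartheta_2\fs\,E_*(G_{\gamma_1}\cdots G_{\gamma_i})\tp E_*^\perp G_{\gamma_i}\cdots G_{\gamma_k}$.
\end{enumerate}
Here $E_*$ runs over the two projections. These are the \emph{up steps}. Each raises the degree by one and leaves a chain of positive length.

We iterate $r$ times, stopping a term as soon as its chain has length zero. If $\fm$ has degree $D$ and positive length, and $P$ is deterministic, the result is
\begin{equation}\label{eq:exp}
\E\Tr P\fm=\sum_{k=1}^r\sum\wt O(1)\,\E[\fs']\Tr(PE\cR_{\gamma_1'}\cdots\cR_{\gamma_k'})
+\wt O\Big(\max_{E,\gamma}\norm{PE\cR_\gamma}_2\,\eps^{r-1}\eps^{-(D+r)/2}\Big).
\end{equation}
The inner sum has $\wt O(1)$ terms. The remainder collects the terms that have not stopped, bounded by \eqref{eq:size} and $\norm{\cR_\gamma}\lesssim\eps$. The last step of a stopped term is a down step. Hence $\deg\fs'=D+k-2$ if all earlier steps were up steps, and $\deg\fs'\le D+k-4$ otherwise. If $\vartheta=0$, no barred labels are created.

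\begin{proof}[Proof of Theorem~\ref{thm:path}]
We have $\dot G_j=(1-G_jW)\dot\cR_j(1-WG_j)$, and so
\[
\dot L=\frac12\sum_js_j\Tr\dot\cR_j(W-WG_jW),\qquad
\dot\Xi=2\Lambda^{-2}\sum_j\Tr\dot\cR_j(1-WG_j)G_j(1-G_jW).
\]
In $\E\dot\Psi$ we remove the explicit factors $W$ by integration by parts, first on the right and then on the left. Each removal adds at most one factor $G$. Thus $\E\dot\Psi$ is a combination of $\wt O(1)$ terms $\E\Tr\dot\cR_j\fm$ with $\deg\fm\le3$. The terms with a chain of length zero vanish, since $\Tr\dot\cR_jE=0$.

To the other terms we apply \eqref{eq:exp} with $r=4$. The remainder is $\wt O(\eps^4\eps^{-7/2})$. The traces with even $k$ vanish. For $k=1$ and $k=3$ the weights have degrees at most $2$ and $4$, and the traces are those in \eqref{eq:stat} or their conjugates. Indeed, barred labels occur only in the real case, where $\cR_{\bar j}$ is the matrix associated with $R(\ol{w_j})$. These terms contribute $\wt O(\eps^{-1}\eps^{3/2}+\eps^{-2}\eps^{5/2})=\wt O(\eps^{1/2})$.
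\end{proof}

\subsection{Changing the symmetry class}

\begin{proof}[Proof of Proposition~\ref{prop:sym}]
We let $\vartheta$ run from $0$ to $1$. Put
\[
\kappa=\Tr UU\tp,\qquad \mu=|1-\kappa|/\eps\in[\eps^{-\fc},3/\eps],\qquad g=1-\vartheta+|1-\kappa|\ge\mu\eps .
\]
We have $|1-\vartheta\kappa|\ge1-\vartheta-O(\eps)$ and $|1-\vartheta\kappa|\ge|1-\kappa|-2(1-\vartheta)$, so $|1-\vartheta\kappa|\ge g/5$. Next, $\norm{U-\ol U}_2^2=2\norm U_2^2-2\re\kappa\lesssim\mu\eps$, and $\Tr VU\tp=\Tr V(\ol U-U)^*$ in \eqref{eq:decomp}. It follows that
\begin{equation}\label{eq:kappa}
\Tr R_jR_l\tp=\kappa+O(\eps\mu^{1/2}).
\end{equation}

Call a trace $\fq=\Tr EG_{\gamma_1}\cdots G_{\gamma_k}$, with $k$ even, \emph{mixed} if both types of labels occur. After a cyclic shift we may assume that $\gamma_1$ and $\gamma_k$ have different types. Then $\kappa_\fq=\Tr E\cR_{\gamma_1}\cR_{\gamma_k}$ is one of the numbers \eqref{eq:kappa} or its conjugate, so $|1-\vartheta\kappa_\fq|\ge g/6$.

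Let $\fs$ be a weight and $D=\deg\fs+k$. We expand $\E[\fs\fq]$ by \eqref{eq:exp} with $P=1$ and $r=5$. Only terms that stop after two or four steps survive. There are two ways to stop after two steps. One consists of two down steps and requires $k=2$. The other is an up step of kind (b) with $i=k$, followed by a down step, and it gives $\vartheta\kappa_\fq\E[\fs\fq]$. Therefore
\begin{equation}\label{eq:mixed}
(1-\vartheta\kappa_\fq)\E[\fs\fq]=\mathbf 1_{k=2}\,\kappa_\fq\E\fs+\sum\wt O(\eps^2)\,\E\fs'+\wt O(\eps^{(3-D)/2}).
\end{equation}
Each $\fs'$ has degree $D+2$ and arises from three up steps and one down step. The other four-step terms are absorbed in the error.

Every such $\fs'$ contains a mixed trace, or vanishes. To see this, note that the initial chain has two adjacent factors of different types. An up step doubles one factor, cuts between the two copies, and possibly transposes a piece. It never separates adjacent factors, so such a pair persists. After the three up steps the chain has length one, so the pair lies in a trace.

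We use \eqref{eq:mixed} twice. First take $\fs=\theta(\Xi/2)\ol\fq$, which is a weight because the $G_\gamma$ are Hermitian. By \eqref{eq:size} we obtain $g\,\E[\theta(\Xi/2)|\fq|^2]\lessapprox\eps^{1-k}$. By the Schwarz inequality, any weight $\fs'$ with cutoff $\theta$ that contains a mixed trace then satisfies $\E|\fs'|\lessapprox\eps^{-\deg\fs'/2}\mu^{-1/2}$. Inserting this into \eqref{eq:mixed} with $D=2$ gives
\begin{equation}\label{eq:mixed2}
\E[\fs\fq]=\mathbf 1_{k=2}\,\frac{\kappa_\fq}{1-\vartheta\kappa_\fq}\E\fs+\wt O(\mu^{-1/2}g^{-1}).
\end{equation}
By \eqref{eq:kappa}, we may replace $\kappa_\fq$ here by $\kappa$ or $\ol\kappa$ at the same cost.

Now $\partial_\vartheta\E\Psi=\frac12\E(\wt\E_1-\wt\E_0)\partial^2\Psi$, where $\wt\E_1$ and $\wt\E_0$ average over real and complex $\wt W$. By \eqref{eq:der} and \eqref{eq:wick}, this is a combination of terms $\E[\fs\fq]$ with $\fq$ mixed and $D=2$. The terms with a derivative of $\theta$ have $k\ge4$. The remaining terms are
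\[
\frac18\sum_{j,l,E}s_js_l\,\E\big[\theta(\Xi)\phi''(L)\Tr EG_{\bar l}G_j\big]-\frac14\sum_{j,E}s_j\,\E\big[\theta(\Xi)\phi'(L)\Tr EG_{\bar j}G_j\big].
\]
Their leading parts in \eqref{eq:mixed2} do not depend on $j,l$, and they cancel because $\sum s_j=0$. Hence $|\partial_\vartheta\E\Psi|\lessapprox\mu^{-1/2}/g$. Since $\int_0^1\dd\vartheta/g\le C\log(1/\eps)$, the total change is $\wt O(\eps^{\fc/2})$. Choosing $\delta$ small and using \eqref{eq:reduce} finishes the proof.
\end{proof}

\subsection{Replacing the entries}
In this subsection $d=N$ and $N^{-1/2}\lesssim\eps\lesssim N^{-1/2}$. We first show that the Gaussian resolvent is delocalized.

\begin{lem}\label{lem:l4}
Let $R$ satisfy \eqref{eq:crit}, let the noise be Gaussian, and fix $\nu\in(0,1)$. Then
$\P(\norm T_4^4>N^{-1+\nu/2})\lesssim N^{-c\nu}$.
\end{lem}

\begin{proof}
We use Section~\ref{sec:exp} with the single matrix $R$ and with $\phi=1$. The quantity $|T_{ba}|^4$ is a product of four entries of $G$, with indices in $\{a,N+b\}$. More generally, consider a weight times four factors, each an entry with such indices of a matrix $QHQ'$. Here $H$ is a chain, and $Q,Q'$ are products of matrices $\cR_\gamma$ and $E$.

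In each step we choose a factor whose chain has positive length and apply \eqref{eq:res} to its first $G$. Besides the down step and (a)--(c), the derivative may now act on another factor. By \eqref{eq:wick},
\[
\wt\E\big[(x_1\tp\wt W_\gamma y_1)(x_2\tp\wt W_{\gamma'}y_2)\big]=\sum_E\big(\vartheta_1(x_1\tp Ey_2)(x_2\tp E^\perp y_1)+\vartheta_2(x_1\tp Ex_2)(y_2\tp E^\perp y_1)\big).
\]
Each of $y_1,x_2,y_2$ contains a $G$. So we again get two factors of the same form, both with chains of positive length, and the degree rises by one. We count this as an up step.

We perform $16$ steps. Terms that still have a chain of positive length are $\wt O(\eps^{16}\eps^{-10})=\wt O(\eps^6)$. In any other term, the four factors are entries of products of $r_1,\dots,r_4\ge1$ matrices $\cR_\gamma$. At least four of the $\sum r_i$ steps were down steps, so the weight has degree at most $\sum(r_i-1)$. We assign the share $\eps^{-(r_i-1)/2}$ of its bound to the $i$th factor. If $r_i\ge2$, that factor then contributes $O(\eps^{(r_i+1)/2})=O(\eps^{3/2})$. If $r_i=1$, it contributes at most $|R_{ba}|$. Thus
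\[
\E\big[\theta(\Xi)\norm T_4^4\big]\lessapprox\sum_{a,b}\big(\eps^6+|R_{ba}|^4\big)\le N^2\eps^6+\norm R^2\norm R_2^2\lesssim N^{-1}.
\]
Take $\delta$ to be a small multiple of $\nu$, and use Markov's inequality and Lemma~\ref{lem:apriori}(iii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:iid}]
We may assume $p\le3$. Fix $\nu\in(0,1/8)$ such that $2-3p/4+p\nu/2<0$. Let $L$ be as in \eqref{eq:L} with at most $N^{c_1\nu}$ points, where $c_1$ is a small constant. In this proof we use only $\sum|s_j|\lesssim1$. Define
\[
\cN^4=N^{1-\nu}\sum_j\norm{T_j}_4^4,\qquad
\omega_{ab}^4=\sum_j|(T_j)_{ba}|^4+N\sum_j\norm{T_je_a}_4^4\norm{e_b\tp T_j}_4^4,
\]
with $\cN=\infty$ if some $F(w_j)=0$. By Lemma~\ref{lem:l4}, $\cN\le1$ with probability $1-O(N^{-c})$ for Gaussian noise. For every $Y$,
\begin{equation}\label{eq:omega}
\cN\le4\quad\Longrightarrow\quad\sum_{a,b}\omega_{ab}^4\le CN^{-1+2\nu}.
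\end{equation}

\emph{Changing one entry.} Adding $x$ to $Y_{ab}$ has the effect
\begin{equation}\label{eq:rankone}
F(w_j)\mapsto F(w_j)\big(1+x(T_j)_{ba}\big),\qquad T_j\mapsto T_j-\frac{x\,T_je_ae_b\tp T_j}{1+x(T_j)_{ba}} .
\end{equation}
In particular $T_je_a$ and $e_b\tp T_j$ are divided by $1+x(T_j)_{ba}$. If $|x|\omega_{ab}\le1/2$, then $\omega_{ab}$ changes by a factor between $1/4$ and $4$, and $\cN$ changes by at most $2|x|\omega_{ab}$.

Suppose that $0\le\phi\le1$, and put $\Psi_4=\phi(L)\theta(\cN^4)$. Fix all entries of $Y$ except $Y_{ab}$, and let $\psi(x)$ be the value of $\Psi_4$ at $Y_{ab}=x$. Let $\cN^0$ and $\omega^0_{ab}$ be evaluated at $Y_{ab}=0$. Let $\zeta$ be distributed as $\sqrt NX_{ab}$, and let $\zeta'$ be standard Gaussian over $\F$. We claim that
\begin{equation}\label{eq:onesided}
\E\psi(\zeta)-\E\psi(\zeta')\ge-CK^C(\omega^0_{ab})^p\,\mathbf 1_{\cN^0\le3}-N^{-3}.
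\end{equation}

Suppose first that $\cN^0\le3$. By \eqref{eq:rankone} and H\"older's inequality, the derivatives of $L$, $\cN^4$ and $\psi$ of order $k\le3$ are $O((\omega^0_{ab})^k)$ on $|x|\omega^0_{ab}\le1/2$. So $\psi$ differs from its second order Taylor polynomial at $0$ by $O((|x|\omega^0_{ab})^3)$ on this set. Outside it, the difference is $O((|x|\omega^0_{ab})^2)$ because $|\psi|\le1$. In both regions it is $O((|x|\omega^0_{ab})^p)$. The first two moments of $\zeta$ and $\zeta'$ agree, and \eqref{eq:onesided} follows.

Suppose next that $\cN^0>3$. Then $\psi(x)=0$ for $|x|\le N^{1/8}$. Otherwise $\cN\le2$ at such an $x$, and \eqref{eq:omega} and \eqref{eq:rankone}, applied with $-x$, would give $\cN^0\le3$. Hence $\E\psi(\zeta')\le N^{-3}$, while $\E\psi(\zeta)\ge0$. This proves \eqref{eq:onesided}.

\emph{Interpolation.} Let $Y^t$ have independent entries, each distributed as $\sqrt NX_{ab}$ with probability $t$ and Gaussian otherwise. Then $\frac{\dd}{\dd t}\E\Psi_4(Y^t)$ is the sum over $a,b$ of the expected left sides of \eqref{eq:onesided}. The entry $Y^t_{ab}$ is independent of $(\cN^0,\omega^0_{ab})$, and $|Y^t_{ab}|\le2$ with probability at least $3/4$. On this event, $\cN^0\le3$ implies $\cN\le4$ and $\omega^0_{ab}\le4\omega_{ab}$. By \eqref{eq:omega} and H\"older's inequality,
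\[
-\frac{\dd}{\dd t}\E\Psi_4(Y^t)\le CK^C\,\E\Big[\mathbf 1_{\cN\le4}\sum_{a,b}\omega_{ab}^p\Big]+N^{-1}\lesssim N^{2-3p/4+p\nu/2}+N^{-1}\lesssim N^{-c}.
\]

\emph{Conclusion.} We have shown that $\E\Psi_4(Y^1)\ge\E\phi(L(Y^0))-O(N^{-c})$. The case $\phi=1$ shows that $\cN(Y^1)\le2$ with probability $1-O(N^{-c})$. For general $\phi$ we apply the inequality to $(1\pm\phi)/2$ and obtain
\[
\E\phi(L(Y^1))=\E\phi(L(Y^0))+O(N^{-c}).
\]
Taking $L=\log|F(0)|$ and a smooth step function $\phi$, Lemma~\ref{lem:apriori}(ii) gives $\P(\log|F(0)|<-t_0-1)\lesssim N^{-c}$ for $Y^1$. So \eqref{eq:sample}, with $t_0$ increased by one and $m$ a small power of $N$, is effective for both noises. This proves the proposition.
\end{proof}

\section{Path construction}

We prove Proposition~\ref{prop:family} in two steps. In this section the noise is real or complex Gaussian.

\subsection{Step 1: Changing the scale}

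\begin{lem}\label{lem:scale}
Let $\lambda^2\in[1/8,1/2]$ and let $d$ be large. There is a real diagonal matrix $D$ of size at most $d^C$, with $\norm D\le d^{-6}$ and $\norm D_2^2=1-\lambda^2$, that has the following property. The noises $Y$ and $Y'$ can be coupled so that, with probability at least $1-C/d$,
\[
\det\big(1+Y'(\lambda R\oplus D)\big)=c_{Y'}\det(1+YR)\qquad\text{for all }R\in\C^{d\times d},
\]
where $c_{Y'}\neq0$ does not depend on $R$.
\end{lem}

\begin{proof}
It suffices to treat $a=1-\lambda^2\in(0,1/9]$ instead, and to apply the result $18$ times. Let $M=d^{12}$ and $D=\sqrt{a/M}\,I_M$. Split $Y'$ into blocks of sizes $d$ and $M$. By the Schur complement formula,
\[
\det\big(1+Y'(\lambda R\oplus D)\big)=\det(1+Y_{11}D)\det(1+\widehat YR),
\]
where $\widehat Y=\lambda(Y_{00}-Y_{01}SY_{10})$ and $S=D(1+Y_{11}D)^{-1}$. Given $Y_{10}$ and $Y_{11}$, the rows of $\widehat Y$ are independent centered Gaussians with covariance $\Sigma=\lambda^2(1+Y_{10}^*S^*SY_{10})$. We show that $\Sigma$ is close to the identity.

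Let $Z=M^{-1/2}Y_{11}$. The following statements hold outside an event of probability $CM^{-2}$. First, $\sqrt a\norm Z\le0.9$, so $\norm S\le CM^{-1/2}$. Second, Householder reflections fixing $e_1$ bring $Z$ to upper Hessenberg form, as in \cite{Tr}. The entries on and above the diagonal remain Gaussian of variance $1/M$. The $k$th subdiagonal entry is the norm of a vector of $M-k$ such Gaussians. Hence the first $J=\lceil\log^2M\rceil$ columns differ from those of the shift $e_k\mapsto e_{k+1}$ by at most $M^{-2/5}$ in norm. In this basis, $1+\sqrt aZ$ maps $\sum_{k<J}(-\sqrt a)^ke_{k+1}$ to $e_1$, up to an error $CM^{-2/5}$. Therefore
\[
\big|\norm{(1+\sqrt aZ)^{-1}e_1}^2-(1-a)^{-1}\big|\le CM^{-2/5}.
\]
By symmetry and a union bound, with probability at least $1-C/M$ this holds for all columns. Then $|\norm S_2^2-a/(1-a)|\le CM^{-2/5}$.

Given such a $Y_{11}$, the matrix $Y_{10}^*S^*SY_{10}$ has mean $\norm S_2^2I_d$, and its entries have variance at most $C\norm{S^*S}_2^2\le C/M$. Since $\lambda^2(1+a/(1-a))=1$, we get $\E[\norm{\Sigma-1}_2\mid Y_{11}]\le CdM^{-2/5}$. By Pinsker's inequality, the total variation distance between $\widehat Y$ and $Y$ is at most $Cd^{3/2}M^{-2/5}+C/M\le C/d$.
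\end{proof}

Let $R,R'$ be as in Proposition~\ref{prop:family}. Their dimensions are at least $1/\eps$, by \eqref{eq:crit}. Choose $\lambda^2=1/4$ and $\lambda'^2=\eps/(4\eps')$, and set
\[
\wt R=\lambda R\oplus D,\qquad\wt R'=\lambda'R'\oplus D'.
\]
Since $\lambda^2(1+\eps h_\bp)+1-\lambda^2=1+\lambda^2\eps h_\bp$, both families are admissible with parameter $\bp$ and with the \emph{same} scale $\eps_*=\eps/4$. They are real if $R,R'$ are real. By Lemma~\ref{lem:scale}, it suffices to compare $\cZ_{\wt R}$ and $\cZ_{\wt R'}$.

\subsection{Step 2: Connecting two families of equal scale}
Define $\Psi$ with the scale $\eps_*$. Its law is unchanged if we permute the blocks of a direct sum or append a zero block. Decompose $\wt R=uU+V$ and $\wt R'=u'U'+V'$ as in \eqref{eq:decomp}. Up to errors $O(\eps^{3/2})$, the quantities $u(w)$, $\norm U_2^2$ and $\Tr V(w)V(w')^*$ are determined by $\eps_*h_\bp$. So they agree with their primed versions to this precision. We use three paths, with $t\in[0,\pi/2]$.

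The first path is
\[
R_t=(u_tU+\cos t\,V)\oplus\sin t\,V',\qquad u_t=u+\frac{2t}\pi(u'-u).
\]
It leads from $\wt R$ to $u'U\oplus V'$. By orthogonality,
\[
\Tr\dot R_t(w)R_t(w')^*=\dot u_t(w)\ol{u_t(w')}\norm U_2^2+\sin t\cos t\big(\Tr V'(w)V'(w')^*-\Tr V(w)V(w')^*\big)=O(\eps^{3/2}).
\]
Moreover $\norm{\dot R_t}_2\lesssim\eps^{1/2}$, $\norm{R_t}_2\lesssim1$ and $\norm{R_t}\lesssim\eps$, which gives the second bound in \eqref{eq:stat}. The second path is given by the same formula with $\wt R'$ in place of $\wt R$. It leads from $\wt R'$ to $u'U'\oplus V'$.

The third path is $R_t=u'U_t\oplus V'$, where
\[
U_t=\frac{\cos t\,\lambda R(0)\oplus\sin t\,\lambda'R'(0)}{(\cos^4t+\sin^4t)^{1/4}}\ \oplus\ \rho_t(\cos t\,D\oplus\sin t\,D')
\]
and $\rho_t>0$ is defined by $\norm{U_t}_2^2=\cos^2t\,\norm U_2^2+\sin^2t\,\norm{U'}_2^2$. The squared Hilbert--Schmidt norm of the first summand is at most $\sqrt2/2+O(\eps)<3/4$. Hence $\rho_t$ is well defined, $\rho_t$ and $\dot\rho_t$ are bounded, and $\rho_0=\rho_{\pi/2}=1$. So this path joins the endpoints of the first two.

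Each block of $U_t$ is a real multiple of a fixed matrix. Therefore
\[
\Tr\dot U_tU_t^*=\frac12\frac{\dd}{\dd t}\norm{U_t}_2^2=O(\eps^{3/2}),\qquad
\Tr\dot U_tU_t^*U_tU_t^*=\frac14\frac{\dd}{\dd t}\Tr|U_t|^4=O(\eps^{5/2}).
\]
In the last estimate we used that $\lambda^4\Tr|R(0)|^4$ and $\lambda'^4\Tr|R'(0)|^4$ both equal $\eps_*^2+O(\eps^{5/2})$, and that $D,D'$ contribute $O(\eps^{12})$. Thus \eqref{eq:stat} holds.

All three paths consist of real families if $R,R'$ are real. By Theorem~\ref{thm:path}, the values of $\E\Psi$ for $\wt R$ and $\wt R'$ differ by $\wt O(\eps^{1/2})$. With $\delta$ small, \eqref{eq:reduce} now proves Proposition~\ref{prop:family}.\qed

\section{Proof of the main results}

We will pass from laws to moments as follows. Let $f$ be as in the definition of $\dd_K$, and suppose that $\E\cZ(f)^{2k}$ and $\E\cZ'(f)^{2k}$ are at most $H$, where $H\ge2$. Testing with $x^k\theta(x^2/t^2)$ and optimizing over $t\ge1$ gives
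\begin{equation}\label{eq:moments}
|\E\cZ(f)^k-\E\cZ'(f)^k|\le C_k\big(H\,\dd_K(\cZ,\cZ')\big)^{1/2}.
\end{equation}
For an admissible family with Gaussian noise and fixed $K$, Lemma~\ref{lem:apriori} and \eqref{eq:jensen} allow $H$ to be a constant multiple of $\log^{2k}(1/\eps)$.

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
For $n\ge K^C$, the family
\begin{equation}\label{eq:ref}
R^{(n)}_\bp(w)=\frac{n^{-1/2}}{1-n^{-1/2}q(w)}\begin{pmatrix}I_n&0\\n^{-1/4}\sigma wI_n&0\end{pmatrix}
\end{equation}
is admissible with scale $n^{-1/2}$ and parameter $\bp$. It is real if $\bp$ is real. Its zero process is $\cZ^{\F,n}_\bp$, restricted to the disc. Proposition~\ref{prop:family} gives $\dd_K(\cZ^{\F,n}_\bp,\cZ^{\F,n'}_\bp)\lesssim n^{-c}$ for $n\le n'\le2n$. Summing over dyadic scales extends this to all $n'\ge n$. By \eqref{eq:moments}, the moments of linear statistics are also Cauchy, uniformly for bounded $\bp$.

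In particular the processes are tight. All limit points have the same laws of smooth linear statistics, so the limit exists and the stated bound holds. For fixed $n$, the law and the moments are continuous in $\bp$ by Hurwitz's theorem, since there are at most $2n$ zeros. Continuity of the limit follows from the uniform convergence.

Let $\F=\C$ and fix $w$. For the family \eqref{eq:ref}, $F(w)$ has the law of $\det(1+rX_1)$, where
\[
r^2=\frac{1+n^{-1/2}\sigma^2|w|^2}{|1-n^{-1/2}q(w)|^2}=1+n^{-1/2}h+O(n^{-1}).
\]
By Kostlan's theorem \cite{Ko}, the squared moduli of the eigenvalues of $\sqrt nX_1$ are distributed, as a set, like independent Gamma variables $\Gamma_1,\dots,\Gamma_n$ with shapes $1,\dots,n$. Rotation invariance and Jensen's formula give
\[
\E\log|F(w)|^2=\sum_{j=1}^n\E\log_+\frac{r^2\Gamma_j}n\longrightarrow\int_0^\infty\E(h-s+\zeta)_+\,\dd s=\frac12\E(h+\zeta)_+^2,
\]
where $\zeta$ is a standard real Gaussian. Here we put $j=n-s\sqrt n$ and used the central limit theorem. The inequality $\log_+x\le(x-1)_+$ and the fourth central moment of $\Gamma_j$ provide a dominating function $C(1+s)^{-3}$, locally uniformly in $w$. Applying $\frac1{4\pi}\Delta=\frac1\pi\partial_w\partial_{\ol w}$ to the limit gives \eqref{eq:density}.
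\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $K\le N^\xi$ for a small $\xi$. Then $N^{-1/2}/2\le\eps\le K^2N^{-1/2}$. By \eqref{eq:taylor}, the family $R(w)=N^{-1/2}(A-\ell w)^{-1}$ is admissible with scale $\eps$ and parameter $\bp$. For $Y=\sqrt NX$ we have
\[
F(w)=\frac{\det(A+X-\ell w)}{\det(A-\ell w)},
\]
so $\cZ_R=\cZ_{A,\ell}$ on the disc. Proposition~\ref{prop:iid} replaces $X$ by a Ginibre matrix. In case (iii), Proposition~\ref{prop:sym} then replaces the real noise by the complex one. Finally, Proposition~\ref{prop:family} replaces $R$ by \eqref{eq:ref} with $n=\lceil\eps^{-2}\rceil$, and Theorem~\ref{thm:limit} concludes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:crit}]
Since $\av{BB^*}=1$, both $z_0$ and $\norm A$ are bounded, and $|\ell|$ is of order $N^{-1/4}$. By Theorems~\ref{thm:limit} and~\ref{thm:main}, only the real case with $y=\im z_0/\ell$ and $|y|\to\infty$ needs an argument. Fix a small $\xi_0>0$. We have
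\[
2|1-\av{BB\tp}|\ge\av{|B-\ol B|^2}=4(\im z_0)^2\av{|B\ol B|^2}.
\]
So Theorem~\ref{thm:main}(iii) applies when $|y|\ge N^{\xi_0}$.

Suppose that $|y|<N^{\xi_0}$. Let $\bp_0$ be the real parameter of $(A_0-\re z_0,\ell)$, and define $\bp'$ by $h_{\bp'}(w,w')=h_{\bp_0}(w+\ii y,w'+\ii y)$. Comparing the expansions \eqref{eq:taylor} at the two base points shows that $|\bp'-\bp|\le C|y|^3N^{-1/4}\to0$. Hence $|\bp_0|\le Cy^2$. We apply Theorems~\ref{thm:main}(ii) and~\ref{thm:limit} with $Cy^2$ in place of $K$, and with $n=\lceil|y|^{C'}\rceil$ for a large constant $C'$. If $\xi_0$ is small, they show that $\cZ_{A,\ell}$ is asymptotically the zero process of $w\mapsto R^{(n)}_{\bp_0}(w+\ii y)$ with real noise.

For any fixed $K$, this shifted family is admissible with scale $n^{-1/2}$ and parameter $\bp'$. Let $U$ be its value at $0$. The lower left block of \eqref{eq:ref} shows that $\norm{U-\ol U}_2^2\ge3y^2n^{-1/2}$ for large $N$. Therefore $|1-\Tr UU\tp|\ge y^2n^{-1/2}\ge n^{-1/2+1/C'}$. Propositions~\ref{prop:sym} and~\ref{prop:family} and Theorem~\ref{thm:limit} now give the complex limit.
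\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:corr}]
By polarization and the Stone--Weierstrass theorem, it suffices to prove that the moments of smooth linear statistics converge. By \eqref{eq:moments} and Theorems~\ref{thm:limit} and~\ref{thm:main}, it is enough to show that the number of points in a fixed disc has moments $N^{o(1)}$. In case (a) this was noted after \eqref{eq:moments}.

In case (b) we use two published results. Let $\xi,D>0$ be arbitrary.
\begin{itemize}
\item The averaged local law \cite[Theorem 3.3]{CCEJ} at the edge point $z_0$. There is a function $m_A(\eta)\in[0,1]$, independent of the law of $X$, such that with probability at least $1-CN^{-D}$,
\[
\big|\eta\av{(|A+X|^2+\eta^2)^{-1}}-m_A(\eta)\big|\le\frac{N^\xi}{N\eta}\qquad\text{for }N^{-1}\le\eta\le N^{100}.
\]
\item The bound \cite[Theorem 2.1]{TV08}, for i.i.d.\ entries of finite nonzero variance and a shift of polynomially bounded norm. There is $D'$ such that $\P(\norm{(A+X)^{-1}}\ge N^{D'})\le CN^{-D}$.
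\end{itemize}
Integrating the local law in $\eta$ shows that $\log\det(|A+X|^2+N^{-2})$ is within $N^{2\xi}$ of a deterministic number. At $\eta=1/N$ it gives $\sum_i(1+N^2s_i^2)^{-1}\le2N^\xi$, where the $s_i$ are the singular values of $A+X$. Together with the second result, this shows that dropping the term $N^{-2}$ changes the log-determinant by at most $N^{2\xi}$.

So with probability at least $1-CN^{-D}$, $\log|F(0)|$ is within $N^{2\xi}$ of a number that does not depend on the law of $X$. Applying this to the Ginibre matrix and using Lemma~\ref{lem:apriori}, we see that this number is at most $2N^{2\xi}$ in modulus. By \eqref{eq:jensen}, a fixed disc contains at most $CN^{2\xi}$ points with probability at least $1-CN^{-D}$. It always contains at most $N$ points, and the claim follows.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:apriori}}\label{app}

By continuity we may assume that $R$ is invertible. Put $M=R^{-1}+Y$, so that $T=M^{-1}$, and
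\[
\cF(\eta)=\det\big(|1+YR|^2+\eta^2|R|^2\big)=|F|^2\det(1+\eta^2|T|^2).
\]

\subsection*{The positive moment}
Let $y$ be a standard complex Gaussian and let $\mathsf e_k$ be the elementary symmetric polynomials of the eigenvalues of $|R|^2$. For every noise and every $R$,
\begin{equation}\label{eq:dual}
\E\cF(\eta)=\sum_k\mathsf e_k\sum_{i=0}^k\binom ki^2i!\,\eta^{2(k-i)}=\E\det\big(1+|\eta+y|^2|R|^2\big).
\end{equation}
This is a case of a known duality for characteristic polynomials; see \cite{BGN,LZ}. To prove it, write $\det(|M|^2+\eta^2)=\sum\eta^{2(d-|I|)}|\det M_{IJ}|^2$ and expand each minor in minors of $R^{-1}$ and of $Y$. As in \cite{BCG}, distinct minors of $Y$ are orthogonal, and a minor of size $i$ has second moment $i!$. A minor of $R^{-1}$ of size $d-k$ can be enlarged by $i$ rows and $i$ columns in $\binom ki^2$ ways. Multiplying by $|\det R|^2$ gives the first identity. The inner sum equals $\E|\eta+y|^{2k}$, which gives the second.

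Now assume \eqref{eq:crit} and $\eta\le2\sqrt\eps$. We write $|\eta+y|^2=v/\eps$ and use $\log(1+x)\le x-x^2/(2+2x)$. For some $K_1,K_2\lesssim1$,
\begin{equation}\label{eq:upper}
\E\cF(\eta)\le\frac1\eps\int_0^\infty\exp\Big(4\sqrt v+K_1v-\frac{v^2}{K_1(1+K_1\eps v)}\Big)\dd v\le\frac{e^{K_2}}\eps .
\end{equation}
The case $\eta=0$ proves (i).

\subsection*{The negative moment}
From now on the noise is Gaussian. We claim that
\begin{equation}\label{eq:lower}
\E\cF(\eta)^{-1}\le Cd^3\eta^{-6},\qquad0<\eta\le1 .
\end{equation}
We start from $\cF(\eta)^{-1}=\pi^{-d}\int_{\C^d}\exp(-\norm{x+YRx}^2-\eta^2\norm{Rx}^2)\,\dd x$. Identify $\C$ with $\R^2$. The coordinates of $YRx$ are i.i.d.\ centered Gaussians with a $2\times2$ covariance matrix $\Sigma(x)$ of trace $\norm{Rx}^2$. Let $p_\Sigma$ be the density of $d$ independent $N(0,\frac12+\Sigma)$ vectors. Then
\[
\E\cF(\eta)^{-1}=\int p_{\Sigma(x)}(x)\,e^{-\eta^2\Tr\Sigma(x)}\,\dd x .
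\]
Divide the space of real symmetric $2\times2$ matrices into cubes of side $1/d$. For each cube there is $\Sigma_1$ with $\Sigma\le\Sigma_1\le\Sigma+4/d$ throughout the cube. For $\Sigma\ge0$ in the cube, $p_\Sigma\le(1+8/d)^dp_{\Sigma_1}$. So the set of $x$ with $\Sigma(x)$ in the cube contributes at most $Ce^{-\eta^2\Tr\Sigma_1}$. At most $Cd^3(1+t)^3$ cubes contain a matrix $\Sigma\ge0$ of trace at most $t$. Summing over the cubes gives \eqref{eq:lower}.

We also need the argument of Sankar, Spielman and Teng \cite{SST}. For deterministic $M_0\in\C^{d\times d}$ and a unit vector $v\in\C^d$,
\begin{equation}\label{eq:sst}
\P\big(\norm{v^*(M_0+\sqrt tY)^{-1}}\ge s/\sqrt t\big)\le C/s .
\end{equation}
Indeed, by splitting $v$ into real and imaginary parts and using orthogonal invariance, we may take $v=e_1$. The reciprocal of the norm is then the modulus of the inner product of the first column with a unit normal to the others. Given the other columns, the real or the imaginary part of this inner product is Gaussian with variance at least $t/2$.

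By \eqref{eq:sst}, $\P(\norm T_2\ge1/\eta)\le Cd^{3/2}\eta$. Since $|F|^2\ge\cF(\eta)\exp(-\eta^2\norm T_2^2)$, \eqref{eq:lower} and Markov's inequality give $\P(|F|^2\le\eta^7/e)\le Cd^3\eta$. Choosing $\eta^7=e^{1-2t}$ proves (ii).

\subsection*{The resolvent bound}
Let $t=\eps^{1+\delta}$ and $s=\eps^{-\delta/5}$. Write $M=M_0+\sqrt tY_1$, where $M_0=R^{-1}+\sqrt{1-t}\,Y_0$ and $Y_0,Y_1$ are independent copies of $Y$. The matrix $\sqrt{1-t}\,R$ satisfies \eqref{eq:crit}. We apply \eqref{eq:upper} and (ii) to it, with $\eta^2=\eps/(1-t)$. With probability at least $1-2\eps$, the singular values $s_i$ of $M_0$ satisfy
\[
\sum_i\min(1,\eps/s_i^2)\le2\log\det(1+\eps|M_0|^{-2})\le k,\qquad\text{where }1\le k\lesssim\log(1/\eps).
\]
Condition on such a $Y_0$. Let $P$ be the perturbation that raises all singular values of $M_0$ below $\sqrt\eps$ to $\sqrt\eps$. It has rank at most $k$ and norm at most $\sqrt\eps$, and $\norm{(M_0+P)^{-1}}_2^2\le k/\eps$.

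Put $R_1=\sqrt t(M_0+P)^{-1}$ and $a=\norm{R_1}_2^2\le k\eps^\delta$. Let $F_1,T_1$ be associated with $R_1$ and $Y_1$, so that $T_1=\sqrt t(M+P)^{-1}$. We have $\E F_1=1$ and $\mathsf e_i\le a^i/i!$. The coefficients of $\eta^0$ and $\eta^2$ in \eqref{eq:dual} therefore give
\[
\E|F_1-1|^2\le2a,\qquad\E\big[|F_1|^2\norm{T_1}_2^2\big]\le2a .
\]
Hence $\norm{(M+P)^{-1}}_2\le s\sqrt{k/\eps}$, except with probability $C(a+s^{-2})$. Applying \eqref{eq:sst} to the right singular vectors of $P$ gives $\norm{PM^{-1}}\le ks\sqrt{\eps/t}$, except with probability $Ck/s$. Since $M^{-1}=(M+P)^{-1}(1+PM^{-1})$, we conclude that
\[
\norm T_2\le2k^{3/2}s^2\eps^{-1/2-\delta/2}\le\eps^{-1/2-\delta}
\]
outside an event of probability $O(\eps^{\delta/6})$. This proves (iii).\qed

\end{document}
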